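\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pr}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Ga}{\Gamma}
\newcommand{\De}{\Delta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\m}{\mathfrak m}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\G}{\mathbb G_a}
\newcommand{\wt}{\widetilde}

\begin{document}
\title{UNIQUENESS OF MAXIMAL IMMEDIATE EXTENSIONS OF VALUED FIELDS OF ARBITRARY RANK}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
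Krull proved that every valued field has a maximal immediate extension, and Kaplansky proved that it is unique under his ``hypothesis A''. We determine all valued fields for which it is unique, with no restriction on rank, cardinality, characteristic or defect. Uniqueness holds exactly when the valuation consists of three layers, any of which may be trivial. The top layer has residue characteristic $0$. The middle layer is a well-ordered tower of discrete valuations with inseparably defectless residue fields. The bottom layer satisfies hypothesis A or has a maximal completion.
\end{abstract}

\tableofcontents

\section{Introduction}

An extension of valued fields is \emph{immediate} if it changes neither the value group nor the residue field. Krull \cite{Kr} showed that every valued field $K$ has a maximal immediate extension. Kaplansky \cite{Ka} showed that it is unique up to $K$-isomorphism in residue characteristic $0$. In residue characteristic $p>0$ he gave counterexamples, and proved uniqueness under \emph{hypothesis A}: the value group is $p$-divisible and the residue field has no finite extension of degree divisible by $p$ (see \cite{KPR} for this formulation).

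Discrete valuations show that hypothesis A is not necessary. It has remained open when its failure forces non-uniqueness; see \cite[Open Problem 2]{Ku00} and the introduction of \cite{BK15}. Partial answers are due to Warner \cite{Wa85} and to Kuhlmann, Pank and Roquette \cite{KPR}. Blaszczok and Kuhlmann found fields with both an algebraic and a transcendental maximal immediate extension \cite{BK15}. They also proved uniqueness for fields with $p$-divisible value group and perfect residue field that have a maximal immediate extension of finite transcendence degree \cite{BK17}. We give a necessary and sufficient condition that applies to every valued field.

\subsection{The Subgroups $\Ga_p$ and $H_*$}
Let $(K,v)$ have value group $\Ga$ and residue field $k$ of characteristic $p>0$. For a convex subgroup $H$ of $\Ga$, let $v_H$ be the coarsening with value group $\Ga/H$, and let $K_H$ be its residue field. The field $K_H$ carries an induced valuation with value group $H$ and residue field $k$.

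Let $\Ga_p$ be the smallest convex subgroup containing $v(p)$, with $\Ga_p=\Ga$ if $K$ has characteristic $p$. Thus $K_H$ has characteristic $p$ whenever $H\subsetneq\Ga_p$. We call a valued field \emph{basic} if it satisfies hypothesis A or its completion is maximal. There is a largest convex subgroup $H_*\subseteq\Ga_p$ such that $K_{H_*}$ is basic (Lemma \ref{hstar}). A valued field is \emph{inseparably defectless} if all its finite purely inseparable extensions are defectless.

We say that $K$ satisfies (U) if any two of its maximal immediate extensions are $K$-isomorphic as valued fields.

\subsection{Main Results}

\begin{thm}\label{main}
A field $K$ as in 1.1 satisfies {\rm(U)} if and only if, for every convex subgroup $H$ with $H_*\subseteq H\subsetneq\Ga_p$,
\begin{enumerate}[(i)]
\item $\Ga/H$ has a least positive element, and
\item $K_H$ is inseparably defectless.
\end{enumerate}
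\end{thm}

Condition (i) says that the convex subgroups from $H_*$ to $\Ga_p$ are well ordered by inclusion, with successive quotients $\Z$. Its necessity takes most of the paper, so we state it separately.

\begin{thm}\label{dense}
If $H_*\subseteq H\subsetneq\Ga_p$ and $\Ga/H$ has no least positive element, then $K$ does not satisfy {\rm(U)}.
\end{thm}

\begin{cor}
Suppose that no archimedean component of $\Ga$ is cyclic; for instance, let $\Ga$ be $p$-divisible of any rank. Then $K$ satisfies {\rm(U)} if and only if $K_{\Ga_p}$ is basic.
\end{cor}

\begin{rem}
Let $I$ be a totally ordered set, and give $K=k(t_i\mid i\in I)$ the monomial valuation with $0<v(t_i)\ll v(t_j)$ for $i<j$. Every $K_H$ is inseparably defectless. Moreover $H_*$ has rank at most $1$, because rational function fields are not henselian. So $K$ satisfies (U) exactly when $I$ is well ordered.
\end{rem}

\subsection{Outline of the Contents}
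Section 2 collects preliminaries. In section 3 we deduce Theorem \ref{main} from Theorem \ref{dense}. The role of separability there goes back to Mac Lane \cite{ML}.

The remaining sections prove Theorem \ref{dense} by contradiction. Section 4 introduces ``small'' subfields. It uses lacunary series in the manner of \cite{MS,BK15}, and the residue field of a coarsened ultrapower, a device found in \cite{AK,JK}. In section 5 we show that (U) forces certain infinite systems of additive congruences to be solvable. The diagonal argument is a simple form of Shelah's black box (see \cite{CG}), which we prove directly in ZFC. Section 6 draws further consequences of (U) by perturbing constant terms of equations, as in Kaplansky's examples. In section 7 we construct a system that is not solvable.

\section{Preliminaries}

\subsection{Classical Facts}
We use Theorems 1--3 of \cite{Ka} on pseudo-Cauchy sequences freely. A field is \emph{algebraically maximal} if it has no proper immediate algebraic extension. For (F1)--(F4), see \cite{Kr,Ka,Wa89}.

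\begin{enumerate}[(F1)]
\item A valued field is maximal if and only if every nested family of balls has a common point. It is then complete, henselian and defectless.
\item $(K,v)$ is maximal if and only if $(K,v_H)$ and $K_H$ are maximal. So if $M$ is a maximal immediate extension of $K$, then $M_H$ is one of $K_H$.
\item Every extension of the residue field of a valued field $F$ is realized by an extension with the same value group. This extension can be taken algebraic over $F(T)$, where $T$ is a set of units with algebraically independent residues.
\item A maximal field is in bijection with the set of functions from its value group to its residue field that have well-ordered support.
\item If $F$ is algebraically maximal with valuation ring $O$ and $g\in F[Y]$, then the value of $g(y)$ attains a maximum (possibly $\infty$) for $y\in O$ \cite[\S1]{Ku10}.
\item If $K$ has a maximal immediate extension of finite degree and every $K_H$ is complete, then $K$ is maximal.
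\end{enumerate}
Fact (F6) follows from (F2) and the main theorem of Couchot \cite{Co}: a valuation with a maximal immediate extension of finite degree is a composite of finitely many almost maximal valuations, that is, valuations with maximal completion.

\subsection{Four Lemmas}

\begin{lm}\label{hstar}
The subgroup $H_*$ exists.
\end{lm}
\begin{proof}
The trivially valued field $K_0$ is basic. Let $H$ be the union of the convex subgroups $H'\subseteq\Ga_p$ with $K_{H'}$ basic, and suppose that $H$ is not one of them. If hypothesis A holds for cofinally many $K_{H'}$, it holds for $K_H$. Otherwise cofinally many $K_{H'}$ have maximal completion. Completion does not change the residue field of a non-trivial coarsening, so $K_{H'}$ is maximal for all $H'\subsetneq H$. Then $K_H$ is dense in each of its immediate extensions. In both cases $K_H$ is basic, a contradiction.
\end{proof}

\begin{lm}\label{descend}
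If $K$ satisfies {\rm(U)}, so does every $K_H$.
\end{lm}
\begin{proof}
By (F3) and (F2), every maximal immediate extension of $K_H$ has the form $M_H$ for a maximal immediate extension $M$ of $K$.
\end{proof}

In the next lemma, $b^I$ runs over the monomials in $b_1,\dots,b_r$ with exponents less than $p$.

\begin{lm}\label{lift}
Let $F$ be a valued field with valuation ring $O$ and residue field $E$ of characteristic $p$. Let $a,b_1,\dots,b_r\in O$ with $\bar a\notin E^p(\bar b_1,\dots,\bar b_r)$, and suppose that $\bar a=\sum x_I^p\bar b^I$ in an extension of $E$. Then there is an extension $F'|F$ with the same value group and residue field $E(x_I)$, containing lifts $\hat x_I$ of the $x_I$ such that $a=\sum\hat x_I^pb^I$. Its valuation ring is a localization of $O[\hat x_I]$, and $F'|F$ has the same transcendence degree as $E(x_I)|E$.
\end{lm}
\begin{proof}
Let $A$ be the localization of $O[X_I]$ at the kernel of $O[X_I]\to E(x_I)$, and let $g_1=a-\sum X_I^pb^I$. Some derivation $D$ of $E$ kills the $\bar b_i$ and sends $\bar a$ to $1$. Extend it by $DX_I=0$. Then $D\bar g_1=1$, so $\bar g_1$ belongs to a regular system of parameters $\bar g_1,\dots,\bar g_h$ of $A\otimes_OE$. Lift the other parameters to $A$.

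By \cite[Tag 0470]{St}, $g_1,\dots,g_h$ is a regular sequence and $A'=A/(g_1,\dots,g_h)$ is flat over $O$. Its closed fibre is the field $E(x_I)$. By Moret-Bailly \cite{MB}, a flat local $O$-algebra, essentially of finite type, whose closed fibre is a field is a valuation ring with the same value group as $O$. Let $F'$ be the fraction field of $A'$. Both transcendence degrees equal the number of variables minus $h$.
\end{proof}

\begin{lm}\label{sep}
Let $\Omega|E$ be a separable extension in characteristic $p$, and let $\beta\in E\setminus\Omega^p$. If $x,y\in\Omega$ and $x^p+\beta y^p\in E$, then $y\in E$.
\end{lm}
\begin{proof}
The elements $1,\beta,x^p+\beta y^p$ of $E$ are linearly dependent over $\Omega^p$, hence over $E^p$. Since $1,\beta$ are independent over $\Omega^p$, we get $y^p\in E^p$.
\end{proof}

\section{Proof of Theorem \ref{main}}
In this section we assume Theorem \ref{dense}.

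\subsection{Sufficiency}
Assume (i) and (ii), and let $M,M'$ be maximal immediate extensions of $K$. We construct compatible $K_H$-isomorphisms $M_H\to M'_H$ for $H_*\subseteq H\subseteq\Ga_p$ by transfinite induction. For $H=H_*$, use Kaplansky's theorem or the uniqueness of the completion.

Suppose that $H$ is the successor of $H'$. The coarsening by $H'$ gives a discrete valuation ring $R\subset K_H$ and complete discrete valuation rings $S\subset M_H$, $S'\subset M'_H$, all with the same uniformizer. By (ii), the immediate extension $M_{H'}|K_{H'}$ is separable \cite[\S2.1]{Ku10}. Hence $S$ is formally smooth over $R$ for the adic topology \cite[Theorems 26.9 and 28.10]{Ma}. The given isomorphism of residue fields therefore lifts to an $R$-homomorphism $S\to S'$, which is bijective by completeness.

If $H$ is a limit, the valuation ring of the complete field $M_H$ is the inverse limit of those of the $M_{H'}$, $H'\subsetneq H$. The same holds for $M'$, and we pass to the limit.

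Finally, if $\Ga_p\ne\Ga$, then $v_{\Ga_p}$ has residue characteristic $0$. Lifting a transcendence basis and using Hensel's lemma, we lift $M_{\Ga_p}\to M'_{\Ga_p}$ to a $K$-isomorphism between subfields of $M$ and $M'$ having these residue fields. Kaplansky's theorem for $v_{\Ga_p}$ extends it to $M\to M'$. This isomorphism preserves $v$.

\subsection{Necessity}
Assume (U), and let $M$ be a maximal immediate extension. Condition (i) is Theorem \ref{dense}.

\begin{lm}\label{discrete}
If $H_*\subseteq H\subsetneq\Ga_p$, then $M_H|K_H$ is separable.
\end{lm}
\begin{proof}
We work with $v_H$. Let $\pi\in K$ have least positive value. Suppose that the extension is inseparable, and take a minimal $p$-independent subset of $K_H$ that becomes $p$-dependent in $M_H$. Write it as $\{\bar a,\bar b_1,\dots,\bar b_r\}$, where the $\bar b_i$ are $p$-independent in $M_H$ and $\bar a=\sum x_I^p\bar b^I$. The $x_I\in M_H$ are unique, so every $K_H$-automorphism of $M_H$ fixes them.

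Apply Lemma \ref{lift} to a lift $a$ and to $a+\pi$. Enlarge the two resulting fields to maximal fields with the same value group and residue field $M_H$. They are isomorphic by (U). So one field contains lifts $\hat x_I,\hat x'_I$ of the $x_I$ with
$\pi=\sum(\hat x_I'^{\,p}-\hat x_I^p)b^I$.
The right side is divisible by $\pi^2$, because $\pi$ divides $p$ and $\hat x'_I-\hat x_I$. This is impossible.
\end{proof}

We prove (ii) by induction on $H$. Let $L|K_H$ be finite and purely inseparable. By Lemma \ref{discrete}, the completion $\widehat{K_H}\subseteq M_H$ is separable over $K_H$. So $L\otimes\widehat{K_H}$ is a field, namely the completion of $L$.

Let $H=H_*$. If $\widehat{K_H}$ is maximal, it is defectless, and so is $L|K_H$. If hypothesis A holds, then $M_H$ is perfect, and so is $K_H$ by separability.

Let $H\supsetneq H_*$. We claim that $L|K_H$ is defectless for the coarsening by some $H'$ with $H_*\subseteq H'\subsetneq H$. If $H$ is a successor, take its predecessor; complete discretely valued fields are defectless. If $H$ is a limit, choose a basis $b_i$ of $L|K_H$. The coordinate functions on $L\otimes\widehat{K_H}$ are continuous \cite[\S5, no.~2]{Bo}, so there is $\ga\in H$ with $v(\sum c_ib_i)\le\min v(c_i)+\ga$ for all $c_i\in K_H$. Choose $H'$ containing $\ga$ and the $v(b_i)$. Then the residues of the $b_i$ are linearly independent over $K_{H'}$, which proves the claim. The residue extension of $K_{H'}$ is purely inseparable, hence defectless by induction. So $L|K_H$ is defectless.\qed

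\section{Preparation for the Proof of Theorem \ref{dense}}

From now on we assume that $K$ satisfies both (U) and the hypothesis of Theorem \ref{dense}. We fix a maximal immediate extension $M$.

\subsection{Reduction to Two Cases}
We may assume that $v$ has a coarsening $w$, with residue characteristic $p$ and value group $\De$, of one of the following kinds.
\begin{itemize}
\item[(R)] $\De$ is a dense subgroup of $\mathbb R$, and $K$ is not basic.
\item[(L)] $K$ has characteristic $p$, and there are convex subgroups $\De=\De_0\supsetneq\De_1\supsetneq\cdots$ with intersection $0$ such that $\De/\De_j$ has a least positive element for $j\ge1$. Write $w_j$ for the coarsening with value group $\De/\De_j$, and $F_{(j)}$ for the $w_j$-residue field of a field $F$. Then no $K_{(j)}$ is basic, and $|M_{(j)}|=|M|$ for all $j$.
\end{itemize}
Indeed, if some archimedean component $H_2/H_1$ with $H_*\subseteq H_1\subsetneq H_2\subseteq\Ga_p$ is not cyclic, replace $K$ by $K_{H_2}$ and take $w=v_{H_1}$. Lemma \ref{descend} preserves (U), and we are in case (R).

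Otherwise $H$ has no successor among the convex subgroups. Choose a strictly decreasing sequence of archimedean classes in $\Ga_p\setminus H$, and let $H_j$ be the largest convex subgroup missing the $j$-th class. After discarding finitely many terms, $|M_{H_j}|$ is constant. Replace $K$ by $K_{H_0}$, and let $w$ be the coarsening by $\bigcap H_j$. This gives (L).

In both cases $\De$ is densely ordered and has a sequence of positive elements tending to $0$.

\subsection{Admissible Fields}
Unless $v$ is mentioned, all notions now refer to $w$. We write $O_F$, $\m_F$ and $Fw$ for the valuation ring, its maximal ideal and the residue field, and put $\ka=Mw$. For a polynomial $g$, $w(g)$ is the least value of a coefficient. For $\de\in\mathbb Q\otimes\De$ we write
\[
x\equiv y\pmod\de\quad\text{if } w(x-y)\ge\de,\qquad\qquad x\sim y\quad\text{if } w(x-y)>w(x).
\]
Fix $\de_0\in\De$ with $0<2\de_0\le w(p)$.

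\begin{defn}
An \emph{admissible field} is a valued extension $F$ of $(K,w)$ with value group $\De$, whose residue field is identified over $Kw$ with a subfield of $\ka$. It is \emph{maximal admissible} if it is maximal and $Fw=\ka$.
\end{defn}

Composing $w$ with the valuation of $\ka$ makes an admissible field $F$ an immediate extension of $(K,v)$. It lies in a maximal admissible field $M'$, and (U) gives a $K$-isomorphism $M'\to M$ preserving $v$. By an \emph{embedding} of $F$ we mean the restriction of such an isomorphism, for some $M'$. On residue fields it is the restriction of an automorphism of $\ka$.

We say that we are in the \emph{perfect case} if $k=k^p$ and $\Ga=p\Ga$. This occurs only in (R). Then $\De=p\De$, and $\ka$ is perfect because it is defectless. Otherwise we are in the \emph{imperfect case}.

An element $e\neq0$ of an admissible field $F$ is a \emph{non-power} if $v(e-y^p)\le v(e)$ for all $y\in F$. This depends only on $e$ modulo $1$-units for $v$, and not on $F$. A non-power $e$ also satisfies $w(e-y^p)\le w(e)$. The difference of two non-powers with distinct values is a non-power. In the imperfect case, $K$ contains non-powers of arbitrarily small positive $w$-value, and in case (R) the values of its non-powers are dense in $\De$.

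The next lemma chooses a best representative modulo $p$-th powers. For the relation between such representatives and the defect, see \cite{Ku10} and, in mixed characteristic, \cite{Th}.

\begin{lm}\label{best}
Let $F\subseteq L$ be admissible, with $F$ algebraically maximal and $Fw\cap\ka^p=(Fw)^p$. Let $f\in O_F$.
\begin{enumerate}[(a)]
\item There are $g,h\in O_F$ with $f-g^p-h\in pO_F$ and $w(h-y^p)=\min(w(h),pw(y))$ for all $y\in L$.
\item If $y\in O_L$ and $y^{p^n}\equiv f\pmod\de$ with $0<\de\le\de_0$, then $y$ is congruent modulo $\de/p^n$ to an element of $O_F$.
\end{enumerate}
\end{lm}
\begin{proof}
By (F5), choose $g\in O_F$ maximizing $w(f-g^p)$. If $f-g^p\in pO_F$, take $h=0$. Otherwise take $h=f-g^p$. If $h\sim y^p$ with $y\in L$, the hypothesis on $Fw$ gives $h\sim g_1^p$ with $g_1\in O_F$. Then $g+g_1$ contradicts maximality. This proves (a). For $n=1$ in (b), we have $h-(y-g)^p\equiv0\pmod\de$, so $pw(y-g)\ge\de$. Now use induction on $n$.
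\end{proof}

\subsection{The Fields $\wt F$}
Fix a non-principal ultrafilter on $\N$; ``almost all'' refers to it. Let $F$ have value group in $\mathbb Q\otimes\De$. A sequence $(x_n)$ in $F$ is \emph{bounded} if, for every $\ep>0$, we have $w(x_n)>-\ep$ for almost all $n$. It is \emph{null} if, for some $\ep>0$, we have $w(x_n)>\ep$ for almost all $n$. Bounded sequences modulo null sequences form a field $\wt F$ of characteristic $p$.

Let $L$ be admissible. For a $K$-subspace $E\subseteq L$, let $\wt E\subseteq\wt L$ consist of the classes of bounded sequences in $E$. Call $x_1,\dots,x_N\in O_L$ \emph{$\ep$-independent over $E$} if
\[
w\Big(\sum f_ix_i\Big)\le\min w(f_i)+\ep\qquad\text{for all }f_i\in E.
\]
We use the following observations without further comment.
\begin{itemize}
\item After multiplication by a suitable element of $\wt K^\times$, finitely many given elements of $\wt L$ are represented by sequences in $\m_L$.
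\item The classes of $N$ sequences in $O_L$ satisfy no non-trivial linear relation with coefficients in $\wt E$ if and only if, for every $\ep>0$, almost all the corresponding $N$-tuples are $\ep$-independent over $E$. To see this, scale the coefficients by elements of $K$ so that their least value is $0$.
\item Consequently, for admissible $F\subseteq L$, elements of $Lw\subseteq\wt L$ that are linearly independent over $Fw$ are linearly independent over $\wt F$.
\item If $\wt L$ has elements of arbitrarily large degree over $\wt F$, then it has a transcendental one. Indeed, take the class of $(x_n)$, where $1,x_n,\dots,x_n^n$ are $\ep_n$-independent over $F$ and $\ep_n\to0$.
\end{itemize}

\subsection{Small Fields}

\begin{defn}
An admissible field $F$ is \emph{small} if $\wt{M'}|\wt F$ is transcendental for every maximal admissible $M'\supseteq F$. It is \emph{full} if it is small and algebraically maximal and $Fw=\ka$.
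\end{defn}

A small field is not dense in $M'$. If $\ka|Fw$ is transcendental or has elements of unbounded degree, then $F$ is small. We prove in Proposition \ref{Ksmall} that $K$ is small.

\begin{lm}\label{generic}
Let $F\subseteq M'$ be small, and let $E\subseteq M'$ be a finite-dimensional $F$-subspace. For any $n,N\in\N$ and $\ep>0$, there are $X_0,\dots,X_{n-1}\in O_{M'}$ whose monomials of degree at most $N$ are $\ep$-independent over $E$.
\end{lm}
\begin{proof}
We have $\dim_{\wt F}\wt E\le\dim_FE$. Choose $\xi\in\wt{M'}$, transcendental over $\wt F$ and represented in $O_{M'}$. Extend the $\xi$-adic valuation of $\wt F(\xi)$ to a $\mathbb Q$-valued valuation of $\wt{M'}$. It takes finitely many values on $\wt E$. So for large $m$, the powers of $\xi^m$ satisfy no non-trivial relation with coefficients in $\wt E$. Take $X_l=X^{m(N+1)^l}$ for a suitable term $X$ of $\xi$.
\end{proof}

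\begin{lm}\label{small}
Let $F_0\subseteq F_1\subseteq\cdots$ be small. An admissible field $F$ that is algebraic over a countably generated extension $(\bigcup F_n)(t_0,t_1,\dots)$ is small.
\end{lm}
\begin{proof}
Let $M'\supseteq F$ be maximal admissible. Choose $\ga_n\in\De$ decreasing strictly to $0$, elements $\si_n\in K$ of value $-\ga_n$, and $0<\ep_n<\ga_n-\ga_{n+1}$. Recursively choose $X_n\in O_{M'}$ such that $1,X_n,\dots,X_n^n$ are $\ep_n$-independent over the $F_n$-span $E_n$ of the monomials of degree at most $2n$ in the $t_j,X_j$ with $j<n$. Put $b_n=\sum_{j<n}\si_jX_j$. By (F1), there is $b\in M'$ with $w(b-b_n)\ge-\ga_n$ for all $n$.

We claim that $w(b-\alpha)<0$ for every $\alpha$ algebraic over $F(X_0,X_1,\dots)$. Choose $\Phi\neq0$ with $\Phi(\alpha)=0$ and with coefficients in the ring generated by the $F_j$, $t_j$ and $X_j$. For large $n$, the polynomial $\Psi(Y)=\Phi(b_n+\si_nY)$ has degree at most $n$ and coefficients in $E_n$. So $w(\Psi(X_n))\le w(\Psi)+\ep_n$. If $w(b-\alpha)\ge0$, then $\alpha=b_n+\si_n(X_n+d)$ with $w(d)>\ep_n$. This gives $\Phi(\alpha)\sim\Psi(X_n)\ne0$, which proves the claim.

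Put $x_n=b-b_n$. For $\alpha$ algebraic over $F$, the claim gives $w(x_n-\alpha)<0$. Since $w(x_n)\ge-\ga_n$, it follows that $w(x_n-\alpha)\le\min(0,w(\alpha))+\ga_n$. Factoring $g\in F[Y]$, we obtain $w(g(x_n))\le w(g)+\ga_n\deg g$. Hence the class of $(x_n)$ is transcendental over $\wt F$.
\end{proof}

\begin{cor}\label{full}
Let $F$ be small, and let $T$ be a set of units whose residues are algebraically independent over $Fw$. Every admissible field algebraic over $F(T)$ is small. In particular, $F$ lies in a full field.
\end{cor}
\begin{proof}
If $t\in T$, then $F(T\setminus\{t\})$ is small because $\bar t$ is transcendental over its residue field. Apply Lemma \ref{small} to this field, or to $F$ if $T$ is empty. The last assertion follows from (F3).
\end{proof}

\begin{lm}\label{large}
A full field $F$ has a small immediate extension $N$ such that the infinite cardinal $\la=\min_{0\ne c\in\m_N}|O_N/cO_N|$ satisfies $|M|\le\la^{\aleph_0}$.
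\end{lm}
\begin{proof}
In case (R), take $N=F$. Well-ordered subsets of $\mathbb R$ are countable and $\la\ge|\ka|$, so (F4) gives the bound.

In case (L), put $N_0=F$, and let $N_j$ be a maximal immediate extension of $N_{j-1}$ for $w_j$. Then $N_j$ is admissible and $\wt{N_j}=\wt{N_{j-1}}$. So each $N_j$ is small, and so is $N=\bigcup N_j$. If $w(c)>\De_i$, then $|O_N/cO_N|\ge|N_{(i)}|$. It therefore suffices to show that $|M_{(i)}|\le|N_{(i)}|^{\aleph_0}$.

Consider a function $\De_i\to\ka$ with well-ordered support $S$. For $j>i$, let $S_j$ consist of the $s\in S$ whose successor in $S$, if there is one, is not congruent to $s$ modulo $\De_j$. Then $S=\bigcup S_j$, and $S_j$ injects into $\De_i/\De_j$. After choosing coset representatives, the restriction to $S_j$ is encoded by a function
\[
\De_i/\De_j\longrightarrow(\ka^\times\times\De_j)\cup\{0\}
\]
with well-ordered support. For the valuation induced by $w_j$, the field $(N_j)_{(i)}$ is maximal, with value group $\De_i/\De_j$ and a residue field of cardinality at least $|\ka\times\De_j|$. By (F4), there are at most $|N_{(i)}|$ such codes for each $j$. A second application of (F4) bounds $|M_{(i)}|$.
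\end{proof}

\section{Systems of Additive Congruences}

\begin{defn}
A \emph{system} over a full field $F$ is a sequence $(P_j,e_j)_{j\ge0}$, where $e_j\in O_F$ and $P_j\in O_F[Y]$ is a non-zero polynomial of the form $\sum_ic_iY^{p^i}$. It is \emph{obstructed} if no immediate extension $L$ of $F$ contains elements $y_j\in O_L$ with
\[
y_j\equiv e_j+P_j(y_{j+1})\pmod{\de_0}\qquad\text{for all }j\ge0.
\]
\end{defn}

\begin{thm}\label{box}
Under the assumption {\rm(U)}, no system over a full field is obstructed.
\end{thm}

\begin{proof}
Let $(P_j,e_j)$ be a system over $F$. Replace $F$ by the field of Lemma \ref{large}, and let $\la$ be as there. We attach a tower of equations to each $\eta\in\la^\N$. Each tower may be twisted by the $e_j$, independently of the others.

\smallskip\noindent\textbf{Step 1: The coefficients.}
Let $q_j=\deg P_j$, $Q_n=q_0\cdots q_{n-1}$ and $N_n=nQ_n$. Choose positive $\ga_n,\ep_n\in\De$ with
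\[
\ga_0\le\de_0,\qquad 2\ep_n<\ga_n-q_n\ga_{n+1},\qquad Q_n\ga_n\to0,
\]
and choose $\si_n\in K$ of value $-\ga_n$. Work in a maximal admissible field containing $F$. By Lemma \ref{generic}, we can recursively choose integral elements $X_{n,0},\dots,X_{n,n-1}$ whose monomials of degree at most $N_n$ are $\ep_n$-independent over $E_n$. Here $E_n$ is the $F$-span of the monomials of degree at most $N_n$ in the $X_{m,l}$ with $m<n$. Let $F^+$ be generated over $F$ by all the $X_{n,l}$.

By the definition of $\la$, there are $c_s\in O_F$, for $s\in\la^n$, with $n^2N_nw(c_s-c_{s'})\le\ep_n$ whenever $s\ne s'$. Put
\[
a_s=\si_n\sum_{l<n}c_s^{\,l}X_{n,l}\qquad(s\in\la^n).
\]

\smallskip\noindent\textbf{Step 2: The towers.}
Let $\tau:\la^\N\to\{0,1\}$ be any function, and write $\eta|j\in\la^j$ for the initial segment of $\eta$. An ultrapower of $F^+$ contains elements $b_j^\eta$ with
\begin{equation}\label{tower}
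w(b_j^\eta)\ge-\ga_j,\qquad b_j^\eta=a_{\eta|j}+\tau(\eta)e_j+P_j(b^\eta_{j+1})\qquad(j\ge0,\ \eta\in\la^\N).
\end{equation}
Indeed, the first $n$ equations of a tower are solved in $F^+$ by setting $b_n^\eta=0$ and computing downwards. We claim that the field $F^\tau$ generated over $F^+$ by all the $b_j^\eta$ is immediate over $F^+$.

By \eqref{tower}, it is enough to consider an element $\Phi(b_j^{\eta_1},\dots,b_j^{\eta_r})$, where the $\eta_i$ are distinct and $\Phi$ is a non-zero polynomial over the ring $F[X_{m,l}]$. Choose $n\ge\max(j,r)$ so large that the $\eta_i|n$ are distinct, that only $X_{m,l}$ with $m<n$ occur in $\Phi$, and that $\Phi$ has total degree at most $n$ in its variables and the $X_{m,l}$.

We have $b_j^{\eta_i}=G_i(b_n^{\eta_i})$, where $G_i$ is non-constant and has total degree at most $Q_n$ in its variable and the $X_{m,l}$, $m<n$. Hence
\[
\Psi(Y_1,\dots,Y_r)=\Phi\big(G_1(\si_nY_1),\dots,G_r(\si_nY_r)\big)
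\]
is non-zero, has degree at most $N_n$, and has coefficients in $E_n$. Write $c_i=c_{\eta_i|n}$, and let $\Theta(Z_0,\dots,Z_{n-1})$ be obtained from $\Psi$ by substituting $Y_i=\sum_lc_i^lZ_l$. We recover $\Psi$ from $\Theta$ by putting $Z_l=0$ for $l\ge r$ and inverting the Vandermonde matrix $V=(c_i^l)_{l<r}$. Thus
\[
w(\Theta)\le w(\Psi)+N_nw(\det V)\le w(\Psi)+\ep_n.
\]
For $\xi_i=a_{\eta_i|n}/\si_n$, the choice of the $X_{n,l}$ now gives $w(\Psi(\xi_1,\dots,\xi_r))\le w(\Psi)+2\ep_n$. On the other hand, \eqref{tower} gives
\[
w(b_n^{\eta_i}/\si_n-\xi_i)\ge\ga_n-q_n\ga_{n+1}>2\ep_n.
\]
Therefore $\Phi(b_j^{\eta_1},\dots,b_j^{\eta_r})\sim\Psi(\xi_1,\dots,\xi_r)\in F^+$. This proves the claim, so $F^\tau$ is admissible.

\smallskip\noindent\textbf{Step 3: The choice of $\tau$.}
Let $D=M[Y]\times M\times M$. Since $|M|\le\la^{\aleph_0}$, there is an injection $\iota:D\to\la^\N$. Fix a bijection $\langle\ ,\ \rangle:\N^2\to\N$ with $\langle j,m\rangle\ge j$. Say that $\eta$ \emph{codes} a sequence $(d_j)$ in $D$ if $\eta(\langle j,m\rangle)=\iota(d_j)(m)$ for all $j,m$. Each $\eta$ codes at most one sequence. Put $\tau(\eta)=1$ if $\eta$ codes a sequence $(P'_j,e'_j,a'_j)$ for which
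\begin{equation}\label{plain}
w(b_j)\ge-\ga_j,\qquad b_j=a'_j+P'_j(b_{j+1})\qquad(j\ge0)
\end{equation}
has a solution in $M$. Otherwise put $\tau(\eta)=0$.

By (U), there is an embedding $\phi:F^\tau\to M$. Some $\eta$ codes the sequence
\[
(P'_j,e'_j,a'_j)=\big(\phi(P_j),\phi(e_j),\phi(a_{\eta|j})\big).
\]
It is defined by recursion, since the required value of $\eta(\langle j,m\rangle)$ depends only on $\eta|j$.

If $\tau(\eta)=0$, then the $\phi(b_j^\eta)$ solve \eqref{plain}, contrary to the definition of $\tau$. So $\tau(\eta)=1$, and \eqref{plain} has a solution $(b_j)$. Put $y_j=\phi(b_j^\eta)-b_j$. On elements of value at least $-\ga_{j+1}$, the polynomial $P'_j$ is additive modulo $w(p)-q_j\ga_{j+1}\ge\de_0$. Hence
\[
y_j\equiv e'_j+P'_j(y_{j+1})\pmod{\de_0}.
\]
It follows that $\min(0,w(y_j))\ge q_j\min(0,w(y_{j+1}))$. Thus $w(y_j)\ge-Q_n\ga_n$ for all $n\ge j$, and $y_j\in O_M$. Since $Fw=\ka$, the field $M$ is an immediate extension of $\phi(F)$. So the system is not obstructed.
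\end{proof}

\section{Inseparable Equations over Rigid Fields}

\begin{defn}
An admissible field $F$ is \emph{rigid} if there is $\de>0$ such that, for each $f\in O_F$, the images of $f$ under all embeddings lie in finitely many classes modulo $\de$.
\end{defn}

\subsection{Algebraic Elements}

\begin{lm}\label{twist}
In the imperfect case, let $F=K$, or let $F$ be rigid in case {\rm(R)}. If $L\supseteq F$ is admissible, then every element of $\wt L$ that is algebraic over $\wt F$ is separable over $\wt F$.
\end{lm}
\begin{proof}
Otherwise some $\xi\in\wt L$ has minimal polynomial $\tilde g(Y^p)$, with $\tilde g$ separable of degree $d$. After scaling $\xi$, both $\xi$ and the coefficients are represented by integral sequences. So there is $0<\de\le\de_0$, witnessing rigidity, with the following property. For every $\ep>0$ there are $X\in O_L$ and a monic $g\in O_F[Y]$ of degree $d$ such that
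\[
g(X^p)\equiv0\pmod\de,\qquad w(g'(X^p))\le\ep,
\]
and $1,X,\dots,X^{pd-1}$ are $\ep$-independent over $F$.

Choose a set $S\subset K$ of non-powers with distinct values in an interval $(\de',\de/2)$, $\de'>0$. We take $S$ infinite in case (R), and with $d+1$ elements in case (L). Choose $X,g$ as above with $pd\ep<\de'$. Choose $c\in K$ with $v(g'(X^p)-c)>v(c)$, so that $0\le w(c)\le\ep$.

For $e\in S$, the polynomial $g(Y^p)-ce$ has a root $X_e$ in an algebraic closure of $L$ with $w(X_e-X)>\de'/pd>\ep$. Then $h(X_e)\sim h(X)$ for all non-zero $h\in F[Y]$ of degree less than $pd$. So $F(X_e)$ is admissible. Let $\phi_e$ be an embedding of it, and put $Z_e=\phi_e(X_e)^p$.

For $d+1$ elements $e\in S$, the polynomials $\phi_e(g)$ are congruent modulo $\de$ to one monic $G\in O_M[Y]$. For these $e$,
\[
G(Z_e)\equiv ce\pmod\de,\qquad v(G'(Z_e)-c)>v(c).
\]
Each such $Z_e$ differs from a root of $G$ by an element of value greater than $\ep$. So $w(Z_e-Z_{e'})>\ep$ for some $e\ne e'$. By Taylor's formula, $G(Z_e)-G(Z_{e'})$ equals $c(Z_e-Z_{e'})$ up to a $1$-unit for $v$. Also $G(Z_e)-G(Z_{e'})\sim c(e-e')$. Hence $Z_e-Z_{e'}$ is a non-power of value less than $\de/2$. But it is a $p$-th power modulo $pO_M$, a contradiction.
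\end{proof}

\begin{pr}\label{Ksmall}
The field $K$ is small.
\end{pr}
\begin{proof}
Suppose not. Then $\wt M|\wt K$ is algebraic, with elements of bounded degree. In the imperfect case it is separable by Lemma \ref{twist}. In the perfect case $\wt M$ is perfect by Lemma \ref{best}(a), and the bound on degrees forces $\wt K$ to be perfect. So $n=[\wt M:\wt K]$ is finite.

In case (R), every finite-dimensional $\widehat K$-subspace of $M$ has an $\ep$-independent basis for each $\ep>0$, by Riesz's lemma. Hence $[M:\widehat K]\le n$. In case (L), integral elements of $M_{(j)}$ that are linearly independent over $K_{(j)}$ lift to elements that are $\ep$-independent over $K$ for every $\ep>\De_j$. Hence $[M_{(j)}:K_{(j)}]\le n$ for some $j$.

Apply (F6) to the completion of $K$ or of $K_{(j)}$, which is not maximal. We obtain a proper convex subgroup $H\subset\Ga$ such that $K_H$ is not complete and $M_H|K_H$ is finite. The field $K_H$ has characteristic $p$.

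We claim that $\widehat{K_H}|K_H$ is purely inseparable. If $x\in\widehat{K_H}\setminus K_H$ were separable, the valuation would have two independent extensions to $K_H(x)$ \cite[\S8, no.~2]{Bo}, hence to the normal hull of $M_H|K_H$. All extensions to the normal hull are conjugate, hence henselian. By F.~K.~Schmidt's theorem \cite[Theorem 4.4.1]{EP}, the normal hull would be separably closed. Then $K_H$ would have a finite non-trivial absolute Galois group, which is impossible in characteristic $p$.

So some $\bar a\in K_H\setminus K_H^p$ is a $p$-th power in $M_H$. We may assume that it has a lift $a\in K$ with $v(a)\ge0$. The defectless field $M_H$ is imperfect, being finite over $K_H$. Thus we are in the imperfect case, and there is a non-power $e\in K$ with $H<v(e)<v(p)$. Both $K(a^{1/p})$ and $K((a+e)^{1/p})$ have $v_H$-residue field $K_H(\bar a^{1/p})$, so both are immediate for $v$. By (U), $a$ and $a+e$ are $p$-th powers in $M$. Then $v(e-y^p)\ge v(p)$ for some $y\in M$, a contradiction.
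\end{proof}

\subsection{Approximation by $p$-th Powers}
In the imperfect case, let $\beta\in\wt K$ be the class of a sequence of non-powers in $O_K$ whose values tend to $0$. Then $\beta\notin\wt L^p$ for every admissible $L$.

\begin{pr}\label{gap}
In the imperfect case of {\rm(R)}, let $F\subseteq L$ be admissible, with $F$ rigid and not dense in $L$. Then $\wt F+\wt L^p\ne\wt L$.
\end{pr}
\begin{proof}
Suppose that $\wt F+\wt L^p=\wt L$. Then $\wt F$ is algebraically closed in $\wt L$. Indeed, let $\zeta$ be algebraic, and write $\beta\zeta^p=f-\eta^p$ with $f\in\wt F$. The extension $\wt F(\zeta,\eta)|\wt F$ is separable by Lemma \ref{twist}, so $\zeta\in\wt F$ by Lemma \ref{sep}.

\smallskip\noindent\textbf{Step 1.} \emph{There is $z\in L$ such that $\Omega=\wt{F(z)}$ is a proper separable extension of $\wt F$.}

If $Lw\ne Fw$, take a unit $z$ with $\bar z\notin Fw$. Its class $\zeta$ is not in $\wt F$, so $\bar z$ is transcendental over $Fw$, and $F(z)$ carries the Gauss valuation.

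If $Lw=Fw$, take $z$ outside the closure of $F$. Choose $c_n\in F$ with $w(z-c_n)$ increasing strictly to $r=\sup w(z-F)<\infty$, and $s_n\in K$ of value $w(z-c_n)$. The class $\zeta$ of $((z-c_n)/s_n)$ is not in $\wt F$. Suppose that $(c_n)$ is of algebraic type. Then $w(z-\alpha)\ge r$ for some $\alpha$ algebraic over $F$. We can arrange $w(z-\alpha)>r$, because the algebraic closure of $L$ is immediate over that of $F$. Then $\zeta$ lies in $\wt{F(\alpha)}$, so it is algebraic over $\wt F$, which is impossible. Thus $(c_n)$ is of transcendental type.

For separability, let $a_i\in O_F$ and $g_i\in F(z)$ satisfy $\min w(g_i)=0$ and $\sum a_ig_i^p\equiv0\pmod\de$, where $0<\de\le\de_0$. It suffices to find $g_i\in F$ with the same properties. In the Gauss case, clear denominators by a unit, and take the coefficients of a power of $z$ that has a unit coefficient in some $g_i$. In the other case, substitute $c_n$ for $z$ with $n$ large.

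\smallskip\noindent\textbf{Step 2.} For $m\ge1$, write $\beta\zeta^{mp}=f_m-\eta_m^p$ with $f_m\in\wt F$ and $\eta_m\in\wt L$. Then $\eta_m^p\in\Omega$, and $\eta_1\notin\Omega$ by Lemma \ref{sep}.

A relation $\sum d_m^pf_m=0$ with $d_m\in\wt F$ gives $\beta(\sum d_m\zeta^m)^p\in\wt L^p$, hence $\sum d_m\zeta^m=0$. As $\zeta$ is transcendental, the $f_m$ are linearly independent over $\wt F^p$, and therefore over $\Omega^p$. They cannot all lie in $\Omega^p(\beta,\eta_1^p)$. So $[\Omega(\eta_1,\eta_m):\Omega]=p^2$ for some $m$.

Multiply $\beta,f_1,f_m$ by $\si^p$ and $\eta_1,\eta_m$ by $\si$, for suitable $\si\in\wt K^\times$, and pass to a term of the representing sequences. We obtain $0<\de\le\de_0$ witnessing rigidity, a non-power $b\in O_K$, and elements $Z\in O_{F(z)}$, $f,f'\in O_F$, $y,y'\in O_L$ with
\[
y^p\equiv f-bZ^p,\qquad y'^p\equiv f'-bZ^{mp}\pmod\de.
\]
We can also arrange that the $y^iy'^j$, $0\le i,j<p$, are $\ep$-independent over $F(z)$ for some $\ep<\de/2p$.

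\smallskip\noindent\textbf{Step 3.} Let $e\in K$ be a non-power with $\de/2<w(e)<\de$. In an algebraic closure of $L$, take roots
\[
x^p=f-bZ^p,\qquad x_e^p=f'-bZ^{mp}+e.
\]
Both $x-y$ and $x_e-y'$ have value greater than $\de/2p$. Hence $h(x,x_e)\sim h(y,y')$ for every non-zero polynomial $h$ over $F(z)$ of degree less than $p$ in each variable. So $F(z,x,x_e)$ is admissible. Let $\phi_e$ be an embedding of it, and put $Z_e=\phi_e(Z)$.

By rigidity, there are $e,e'$ of distinct values such that $\phi_e$ and $\phi_{e'}$ agree modulo $\de$ on $f$ and $f'$. The first equation shows that $b(Z_e-Z_{e'})^p$ is a $p$-th power modulo $\de$. Since $b$ is a non-power, $b(Z_e-Z_{e'})^p\equiv0\pmod\de$. Therefore $bZ_e^{mp}\equiv bZ_{e'}^{mp}\pmod\de$. The second equation now shows that $e-e'$ is a $p$-th power modulo $\de$. But it is a non-power of value less than $\de$.
\end{proof}

\section{Proof of Theorem \ref{dense}}
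By Theorem \ref{box}, it remains to construct an obstructed system over some full field. Full fields exist by Proposition \ref{Ksmall} and Corollary \ref{full}.

\subsection{The Imperfect Case}
Put $\ka_\infty=\bigcap_n\ka^{p^n}$.

\begin{lm}\label{criterion}
Let $L$ be a full field, and let $F_0,F_1,\ldots\subseteq L$ be admissible fields such that
\begin{enumerate}[(a)]
\item $\ka_\infty\subseteq\bigcup_nF_nw$,
\item $\wt{F_n}\cap\wt L^p=\wt{F_n}^p$ for all $n$,
\item $\wt{F_n}+\wt L^p\ne\wt L$ for all $n$.
\end{enumerate}
Then there is an obstructed system over $L$.
\end{lm}
\begin{proof}
Renumber so that each field occurs infinitely often. Choose $\theta\in\wt L\setminus(\wt{F_j}+\wt L^p)$, represented in $\m_L$. By (b), $(\theta+\eta^p)^{p^j}\notin\wt{F_j}$ for all $\eta\in\wt L$. Hence, given $\de_j>0$, almost every term $e_j\in\m_L$ of $\theta$ satisfies
\begin{equation}\label{avoid}
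(e_j+y^p)^{p^j}\not\equiv f\pmod{\de_j}\qquad\text{for all }y\in O_L,\ f\in O_{F_j}.
\end{equation}
Starting from $\de_0$, choose $e_j$ and $\de_{j+1}\le\min(\de_j,w(e_j))$ recursively, with $\de_j\to0$. Put $P_j=Y^p$.

Suppose that $(y_j)$ solves this system in an immediate extension of $L$. Then $\bar y_j=\bar y_{j+1}^p$ for all $j$, so $\bar y_0\in\ka_\infty$. By (a), $\bar y_0$ has a lift $f$ in some $F_n$. For a large $j$ with $F_j=F_n$,
\[
f\equiv y_0\equiv y_j^{p^j}\equiv(e_j+y_{j+1}^p)^{p^j}\pmod{\de_j}.
\]
Thus $y_{j+1}^{p^{j+1}}\equiv f-e_j^{p^j}\pmod{\de_j}$. By Lemma \ref{best}(b), this congruence still holds with $y_{j+1}$ replaced by an element of $O_L$. That contradicts \eqref{avoid}.
\end{proof}

\subsubsection{Case (L)}
Let $F$ be full, and let $M'\supseteq F$ be maximal admissible. Since $\wt F\ne\wt{M'}$, we have $F_{(j)}\ne M'_{(j)}$ for all $j$. Choose $u_j\in O_{M'}$ whose $w_j$-residue is not in $F_{(j)}$. Let $L$ be a full field containing $F(u_1,u_2,\dots)$, which is small by Lemma \ref{small}. Take $F_n=F$ for all $n$. Then (a) is clear, and (b) follows from Lemma \ref{best}(b).

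For (c), choose $s_j\in K$ of least positive $w_j$-value; then $w(s_j)\in\De_{j-1}$. Suppose that the class of $(s_ju_j)$ lies in $\wt F+\wt L^p$. For some $j$ there are then $f\in F$ and $y\in L$ with $w_j(s_ju_j-f+y^p)>w_j(s_j)$. In characteristic $p$, Lemma \ref{best}(a) applies to every $f\in F$ after scaling. So we may assume that $w(f-y^p)=\min(w(f),pw(y))$.

Then $pw_j(y)\ge w_j(s_j)$. The inequality is strict because a least positive element is not divisible by $p$. Hence $u_j$ and $f/s_j$ have the same $w_j$-residue, a contradiction. So Lemma \ref{criterion} applies.

\subsubsection{Case (R)}
Put $\ka_0=Kw$ and $B_{-1}=\emptyset$. Given $\ka_n$, extend $B_{n-1}$ to a maximal subset $B_n\subseteq\ka_n$ that is $p$-independent in $\ka$. Each $a\in\ka_n$ has a unique expression $\sum x_I^pb^I$, where $x_I\in\ka$ and the $b^I$ are monomials in $B_n$ with exponents less than $p$. Let $\ka_{n+1}$ be generated over $\ka_n$ by all these \emph{coordinates} $x_I$.

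Put $\Lambda=\bigcup\ka_n$ and $B=\bigcup B_n$. Then $\Lambda=\Lambda^p(B)$. By Mac Lane's criterion, $\ka$ is separable over every subfield $E$ with $E=E^p(B)$.

\medskip\noindent\textbf{Subcase 1: $\ka|\Lambda$ is transcendental.}
Let $U\subseteq\ka_\infty$ be a transcendence basis of $\Lambda\ka_\infty|\Lambda$, and put $E=\Lambda(U^{1/p^\infty})$. Then $E=E^p(B)$. For $n\ge1$, let $E_n$ be generated over $E$ by the elements of $\ka$ of degree at most $n$. This is a separable algebraic extension of $E$, so $E_n=E_n^p(B)$ and $\ka|E_n$ is separable. Also $\ka_\infty\subseteq\bigcup E_n$.

If $U$ is empty, then $\ka|E_n$ is transcendental. If $u\in U$, choose $c\in(Kw)^\times$ such that $cu$ has positive value for the henselian valuation of $\ka$. (That valuation is non-trivial on $Kw$, as $\ka\ne Kw$.) For each prime $\ell>\max(n,p)$, the field $\ka$ contains an $\ell$-th root of $1+cu$. It has degree $\ell$ over $E$. It also has degree $\ell$ over $E_n$, because the degrees of finite subextensions of $E_n|E$ have no prime factor greater than $n$. In either case, every admissible field with residue field $E_n$ is small.

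Choose an increasing chain of algebraically maximal admissible fields $F_n$ with $F_nw=E_n$. Their union is small, so it lies in a full field $L$. Condition (a) holds, and (b) follows from Lemma \ref{best}(b).

For (c), take a unit $x\in L$ with $\bar x\notin E_n$, and suppose that $\beta\bar x^p\in\wt{F_n}+\wt L^p$. Scale, pass to a term, and apply Lemma \ref{best}(a). We get a non-power $b\in O_K$ and elements $h\in F_n$, $y\in L$ with
\[
bx^p\sim h-y^p,\qquad \min(w(h),pw(y))=w(b).
\]
If $w(b)\notin p\De$, then $\bar x^p=\overline{h/b}\in E_n$, so $\bar x\in E_n$. If $w(b)=pw(c)$ with $c\in K$, then $\overline{b/c^p}\in E_n\setminus\ka^p$. Dividing by $c^p$ and applying Lemma \ref{sep} to the residues again gives $\bar x\in E_n$. This contradiction proves (c), and Lemma \ref{criterion} applies.

\medskip\noindent\textbf{Subcase 2: $\ka|\Lambda$ is algebraic.}
We construct admissible fields $K=K^{(0)}\subseteq K^{(1)}\subseteq\cdots$ with residue fields $\ka_n$, such that any two embeddings agree modulo $\de_0/p^n$ on the valuation ring of $K^{(n)}$.

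Given $K^{(n)}$, lift each $a\in\ka_n$ to $\hat a\in K^{(n)}$, and treat the elements $a=\sum x_I^pb^I$ in a well-ordered sequence. If the coordinates of $a$ already lie in the current residue field, do nothing. Otherwise Lemma \ref{lift} applies, and we adjoin lifts $\hat x_I$ with $\hat a=\sum\hat x_I^p\hat b^I$. Let $K^{(n+1)}$ be the union. For two embeddings $\phi,\phi'$ of it,
\[
\sum_I\big(\phi(\hat x_I)-\phi'(\hat x_I)\big)^p\phi(\hat b)^I\equiv0\pmod{\de_0/p^n}.
\]
The residues of the $\phi(\hat b)$, $b\in B_n$, are $p$-independent in $\ka$. So $\phi(\hat x_I)\equiv\phi'(\hat x_I)\pmod{\de_0/p^{n+1}}$. The new valuation ring is a localization of the ring generated by the old one and the $\hat x_I$, so the required property follows.

By the statement on transcendence degrees in Lemma \ref{lift}, the field $\bigcup K^{(n)}$ is algebraic over some $K(T)$ as in Corollary \ref{full}. So it lies in a full field $F$. Choose $z$ in a maximal admissible extension of $F$, outside the closure of $F$. Let $L\supseteq F(z)$ be full.

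Inside the henselian field $F$, form $F_n$ from $K^{(n)}$ by successively adjoining roots of monic lifts of separable irreducible residue polynomials. Continue until the residue field is the separable closure of $\ka_n$ in $\ka$. These roots generate $O_{F_n}$ over the valuation ring of $K^{(n)}$. A monic polynomial with separable reduction has finitely many roots in any local ring. So $F_n$ is rigid, by induction along the construction.

Condition (a) holds because $\ka|\Lambda$ is separable algebraic. Condition (b) follows from Lemma \ref{twist}, and (c) from Proposition \ref{gap}. Lemma \ref{criterion} applies once more.

\subsection{The Perfect Case}
We are in case (R), the field $\ka$ is perfect, and $\De=p\De$. Since hypothesis A fails, $k$ has a finite extension of degree divisible by $p$. Hence so does $\ka$.

\begin{lm}\label{poly}
There is a monic separable additive polynomial $\bar P\in\ka[Y]$ with $\bar P(\ka)\ne\ka$ and the following property. If $x_1,\dots,x_r\in\ka$ are linearly independent over $\Fp$, then the map $\ka\to(\ka/\bar P(\ka))^r$, $d\mapsto(x_id)_i$, is surjective.
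\end{lm}
\begin{proof}
Let $\wp(Y)=Y^p-Y$, and let $N|\ka$ be a finite Galois extension of degree divisible by $p$. It is an Artin--Schreier extension of some subfield $N'$, so $\wp(N')\ne N'$. The trace $N\to N'$ is surjective and commutes with $\wp$. Hence $\wp(N)\ne N$. Let $\omega$ generate a normal basis of $N|\ka$, and consider the algebraic group
\[
G=\{(d,g_1,\dots,g_r)\in\G\times(\mathrm{Res}_{N|\ka}\G)^r\mid\wp(g_i)=\omega x_id\}.
\]
Over an algebraic closure, $G$ is the \'etale cover of the $d$-line given by $\wp(g_{i,\si})=\si(\omega)x_id$ for $\si\in\mathrm{Gal}(N|\ka)$. The elements $\si(\omega)x_i$ are linearly independent over $\Fp$, so this cover is connected. Thus $G$ is a smooth connected unipotent group of dimension $1$ over a perfect field, and $G\cong\G$.

Every $G$-torsor therefore has a $\ka$-point. So for any $o_i\in N$ there is $d\in\ka$ with $\omega x_id+o_i\in\wp(N)$ for all $i$.

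For $r=1$ and $x_1=1$, the projection $\G\cong G\to\G$ is a separable additive polynomial $\bar P$, which we make monic by rescaling its variable. We have $\bar P(\ka)=\{d\mid\omega d\in\wp(N)\}$. Taking $o_1\notin\wp(N)$ shows that $\bar P(\ka)\ne\ka$. Taking general $r$ and $o_i\in\omega\ka$ gives the surjectivity.
\end{proof}

Fix a full field $F_0$. Lift $\bar P$ to a monic $P=\sum c_iY^{p^i}\in O_{F_0}[Y]$ of degree $q$, and choose $t\in O_{F_0}$ with $\bar t\notin\bar P(\ka)$. In any extension, $P$ is additive modulo the maximal ideal on the elements of value greater than $-\de_0/q$.

\begin{lm}\label{z}
Let $F\supseteq F_0$ be full, let $(x_\alpha)$ be a family of units of $F$ with $\Fp$-linearly independent residues, and let $0<\de\le\de_0$. There are a full field $F'\supseteq F$ and $z\in F'$ such that $-\de<w(z)<0$ and $x_\alpha z\in P(F')$ for all $\alpha$.
\end{lm}
\begin{proof}
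The field $F$ is not dense in a maximal immediate extension. So it has a pseudo-Cauchy sequence $(a_n)$ without a pseudo-limit in $F$, with $w(a_{n+1}-a_n)$ bounded above. The sequence is of transcendental type because $F$ is algebraically maximal. After an affine change and passage to a tail, $w(a_n)$ is a constant in $(-\de,0)$, and $w(a_n)<w(a_{n+1}-a_n)<0$. Choose $\si\in K$ with $qw(\si)=w(a_n)$.

Fix $n$ and finitely many indices $\alpha$. By (F5), choose $g_\alpha\in\si O_F$ maximizing the value of $o_\alpha=x_\alpha a_n-P(g_\alpha)$. If this value were negative, then $o_\alpha\sim g^q\sim P(g)$ for some $g\in\si O_F$, and $g_\alpha+g$ would be a better choice. So $o_\alpha\in O_F$. By Lemma \ref{poly}, there is $d\in O_F$ with $\bar o_\alpha+\bar x_\alpha\bar d\in\bar P(\ka)$ for the chosen $\alpha$. Thus $x_\alpha(a_n+d)\in P(g'_\alpha)+\m_F$ for some $g'_\alpha\in\si O_F$. The polynomial $P(g'_\alpha+Y)-x_\alpha(a_n+d)$ reduces to $\bar P$, so Hensel's lemma gives $x_\alpha(a_n+d)\in P(F)$.

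Moreover, $w(a_n+d-a_i)=w(a_{i+1}-a_i)$ for $i<n$. By compactness, some elementary extension $F^*$ of the valued field $F$ contains a pseudo-limit $z$ of $(a_n)$ with $x_\alpha z\in P(F^*)$ for all $\alpha$.

The extension $F(z)|F$ is immediate, since $(a_n)$ is of transcendental type. The algebraic closure of $F(z)$ in $F^*$ is immediate as well, because $wF^*/\De$ is torsion-free and $\ka$ is algebraically closed in $F^*w$. Let $F'$ be a maximal immediate algebraic extension of this field. It is full by Lemma \ref{small}.
\end{proof}

Let $f_\alpha\in O_{F_0}$ lift an $\Fp$-basis of $\ka$. We construct full fields $F_j$, units $C_j\in F_j$ and positive $\de_j\in\De$, starting with $F_0$, $C_0=1$ and $\de_0$.

Every element of $O_{F_j}$ is a $p$-th power modulo $p$, by Lemma \ref{best}(a). So there are units $x_{j,\alpha}\in F_j$ with $C_jx_{j,\alpha}^{q^j}\equiv f_\alpha\pmod{\de_0}$. Their residues are linearly independent over $\Fp$. Lemma \ref{z} gives $F_{j+1}$ and $z_j\in F_{j+1}$ with
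\[
-\de_j/q^j<w(z_j)<0,\qquad x_{j,\alpha}z_j\in P(F_{j+1})\quad\text{for all }\alpha.
\]
Choose $\si_j\in K$ with $qw(\si_j)=w(z_j)$, and put
\[
P_j(Y)=z_j^{-1}P(\si_jY),\qquad e_j=t/z_j,\qquad C_{j+1}=C_j(\si_j^q/z_j)^{q^j}.
\]
The leading coefficient $\si_j^q/z_j$ of $P_j$ is a unit, while $e_j$ and the other coefficients have positive values. Choose $\de_{j+1}\le\de_j$ below all these values, in such a way that $\de_j\to0$. The union of the $F_j$ is small, so $(P_j,e_j)$ is a system over a full field containing it.

Suppose that $(y_j)$ is a solution in an immediate extension $L$. By the choice of the $\de_j$, we have $y_0\equiv C_jy_j^{q^j}\pmod{\de_j}$. Write $\bar y_0=\sum m_\alpha\bar f_\alpha$, a finite sum with $m_\alpha\in\Z$. For large $j$ we have $y_0\equiv\sum m_\alpha f_\alpha\pmod{\de_j}$, and therefore
\[
y_j\equiv\sum m_\alpha x_{j,\alpha}\pmod{\de_j/q^j}.
\]
Multiplying by $z_j$ and using the additivity of $P$, we get $z_jy_j\in P(\si_jO_L)+\m_L$. The $j$-th congruence of the system gives $z_jy_j\in t+P(\si_jy_{j+1})+\m_L$. Hence $t\in P(g)+\m_L$ for some $g\in L$. Since $P$ is monic, $g\in O_L$, and so $\bar t\in\bar P(\ka)$. This contradicts the choice of $t$, so the system is obstructed.

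\medskip
In every case we have found an obstructed system over a full field, contrary to Theorem \ref{box}. This proves Theorem \ref{dense}, and with it Theorem \ref{main}.\qed

\end{document}
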